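\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[Equidistribution without rationality]{Generic equidistribution in irrational Hamiltonian isotopy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

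\begin{abstract}
We prove that a generic element of any Hamiltonian isotopy class of area-preserving diffeomorphisms of a compact surface either has equidistributed periodic orbits or has no interior periodic points at all. No rationality assumption is made. We exclude the second alternative on every closed surface except the torus, where Herman showed that it occurs. On surfaces with boundary we exclude it outside an explicit family of finite order mapping classes. One application is the generic existence of homoclinic points in the same Hamiltonian isotopy classes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of main results} Let $Z$ be a compact, connected, oriented surface, possibly with boundary, and let $\omega$ be a smooth area form on $Z$. We denote by $\Diff(Z,\omega)$ the group of diffeomorphisms preserving $\omega$. Its subgroup $\Ham(Z,\omega)$ consists of the time-one maps of Hamiltonians which are locally constant on $\partial Z$ at each time. A \textbf{Hamiltonian isotopy class} is a coset of $\Ham(Z,\omega)$, and is a Baire space in the $C^\infty$ topology. A map $\phi$, or its class, is \textbf{rational} if the cohomology class induced by $\omega$ on the mapping torus of $\phi$ is a real multiple of a rational class.

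Asaoka--Irie \cite{AI16} proved that a generic Hamiltonian diffeomorphism of a closed surface has dense periodic points. This was extended to all rational classes in \cite{CGPZ21, EH21, CGPPZ21}. Prasad \cite{Pra24} refined density to equidistribution, following Irie's work on Reeb flows \cite{Iri21}. Pirnapasov--Prasad \cite{PP25} proved generic equidistribution on surfaces with boundary, in the full group and in rational classes\footnote{Their notion of rationality is slightly more restrictive than ours, which is that of \cite{CEP26}.}. Later work treats punctured surfaces \cite{Zho24} and rational stable hypersurfaces \cite{CEP26}.

These results either assume rationality or achieve it by a perturbation which changes the Hamiltonian isotopy class. The known obstruction is due to Herman \cite{Her79}: small Hamiltonian perturbations of a Diophantine translation of the torus have no periodic points. Edtmair--Hutchings \cite[\S1.1]{EH21} ask which Hamiltonian isotopy classes have the generic density property. We show that rationality is unnecessary outside the following list.

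\begin{defn}\label{defn:exceptional}
A Hamiltonian isotopy class is \textbf{exceptional} if it is not rational and one of the following holds:
\begin{enumerate}[(i)]
\item $Z$ is a torus.
\item $Z$ has positive genus and $b \geq 1$ boundary components, and the maps in the class are isotopic to the generator of a free $\bZ/b$-action on $Z$ which is transitive on the boundary components.
\end{enumerate}
\end{defn}

For instance, a class on a surface with boundary is not exceptional if its mapping class has infinite order, or if the boundary components form more than one orbit.

\subsubsection{Generic density} We first record the qualitative form of our results.

\begin{thm}\label{thm:density}
A $C^\infty$-generic element of any non-exceptional Hamiltonian isotopy class has a dense set of periodic points.
\end{thm}

Together with Herman's example, this gives the following.

\begin{cor}\label{cor:closed}
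Let $Z$ be closed. Periodic points are $C^\infty$-generically dense in every Hamiltonian isotopy class on $Z$ if and only if $Z$ is not a torus.
\end{cor}

\subsubsection{Generic equidistribution} For a finite set $P \subset Z$ and a function $u$, write $P(u) := \sum_{x \in P}u(x)$. A sequence of non-empty finite sets $P_i$ is \textbf{equidistributed} if
$$\lim_{i\to\infty}\frac{P_i(u)}{|P_i|} = \Big(\int_Z\omega\Big)^{-1}\int_Z u\,\omega \qquad\text{for all } u \in C^0(Z).$$
The papers cited above produce equidistributed sequences of \emph{orbit sets}, which are sums of periodic orbits with positive real weights. A finite invariant set is an orbit set with all weights equal to $1$. Our main theorem makes no assumption on the surface or on the class.

\begin{thm}\label{thm:dichotomy}
Let $\Phi$ be any Hamiltonian isotopy class in $\Diff(Z,\omega)$. A $C^\infty$-generic $\phi \in \Phi$ satisfies exactly one of the following:
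\begin{enumerate}[(A)]
\item $\phi$ has an equidistributed sequence of finite invariant sets, which consist of hyperbolic periodic points in $Z \setminus \partial Z$.
\item $\phi$ has no periodic point in $Z\setminus\partial Z$.
\end{enumerate}
\end{thm}

The next theorem contains Theorem~\ref{thm:density} and \cite[Theorem 1.6]{PP25}.

\begin{thm}\label{thm:equidistribution}
If $\Phi$ is not exceptional, then a $C^\infty$-generic $\phi\in\Phi$ satisfies \textup{(A)}. In particular, this holds for every Hamiltonian isotopy class on a closed surface of genus at least two.
\end{thm}

The proof also removes the weights from \cite[Theorem 1.5]{PP25}.

\begin{cor}\label{cor:full_group}
A $C^\infty$-generic element of $\Diff(Z,\omega)$ satisfies \textup{(A)}.
\end{cor}

\begin{rem}
Herman's example shows that \textup{(B)} can hold on an open subset of a class of type \textup{(i)}. We have not been able to decide whether this can happen for type \textup{(ii)}. When $\partial Z$ is connected, these are the irrational classes isotopic to the identity. Theorem~\ref{thm:dichotomy} reduces generic equidistribution in such a class to the creation of a single interior periodic point.
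\end{rem}

\subsection{An application to homoclinic points} Le Calvez--Sambarino \cite{LCS22} proved that transverse homoclinic points are generic in the full group $\Diff(Z,\omega)$ when $Z$ is closed. Our argument gives this within a fixed Hamiltonian isotopy class.

\begin{thm}\label{thm:homoclinic}
For a $C^\infty$-generic element $\phi$ of a non-exceptional Hamiltonian isotopy class, every hyperbolic periodic point in $Z\setminus\partial Z$ has a transverse homoclinic point, and $\phi$ has positive topological entropy.
\end{thm}

\subsection{Outline of proofs} We collapse each boundary component to a point, which generically behaves like a saddle with several prongs. In \S\ref{sec:branches} we show that either every saddle has homoclinic points, or there are finitely many periodic points and their invariant manifolds are disjoint and dense. For closed surfaces this alternative is due to Le Calvez--Sambarino \cite{LCS22}. Our proof for surfaces with boundary follows their strategy, which builds on work of Mather \cite{Mat81} and Oliveira \cite{Oli87}. The two cases then need different ideas.

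\subsubsection{Maps without homoclinic points} Suppose there are two periodic orbits. A Hamiltonian perturbation changes their actions by different amounts. If it never creates a periodic point or an intersection of invariant manifolds, then we show in \S\ref{sec:free} that the unstable manifolds keep their relative order. However, the area of a strip between two unstable manifolds is an action difference, and there are strips of arbitrarily small area. One of these areas would pass through zero, which is impossible. Maps with at most one periodic orbit account for Definition~\ref{defn:exceptional}.

\subsubsection{Maps with homoclinic points} In \S\ref{sec:tangled} we show that the asymptotic cycle of the area measure lies in the span of the homology classes of the periodic orbits. Replacing finitely many periodic points by disks of suitable areas therefore makes the map rational, without changing it elsewhere. The Weyl law for periodic Floer homology then applies. Adjusting areas to gain rationality also appears in \cite{PP25, Pra25, CEP26}. The new point is that the periodic orbits supply enough independent parameters to handle any class.

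\section{Preliminaries}

\subsection{Regular maps} Our sign convention is $\omega(X_H,-) = dH$, and $\psi_H^t$ is the flow of $X_H$. A periodic point is \textbf{nondegenerate} if no eigenvalue of its linearized return map is a root of unity. It is then elliptic or hyperbolic, and it is hyperbolic if it lies on $\partial Z$. A \textbf{branch} is a half of the stable or unstable manifold of a hyperbolic periodic point, with the point removed, which lies in $Z\setminus\partial Z$. We call $\phi \in \Diff(Z,\omega)$ \textbf{regular} if:
\begin{itemize}
\item Every periodic point is nondegenerate, and every component of $\partial Z$ contains one.
\item Each elliptic periodic point has arbitrarily small closed disk neighborhoods invariant under its return map, and arbitrarily small disk neighborhoods bounded by finitely many arcs of branches.
\item Stable and unstable branches intersect transversely.
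\end{itemize}
These are the standard generic conditions of \cite{Rob70, Mos62, Zeh73}; see \cite[\S3.2]{PP25} for nondegeneracy on the boundary. They are achieved by local, hence Hamiltonian, perturbations and by small rotations of the boundary circles, which are Hamiltonian too. So regular maps are residual in $\Diff(Z,\omega)$ and in every Hamiltonian isotopy class.

\subsection{Collapsing the boundary}\label{subsec:collapse} Let $\Sigma$ be the closed surface obtained by collapsing each component of $\partial Z$ to a point. Throughout, $f$ denotes the homeomorphism of $\Sigma$ induced by $\phi$, and $\mu$ the invariant measure induced by $\omega$.

Suppose that $\phi$ is regular. A \textbf{saddle} of $f$ is an interior hyperbolic periodic point or a collapsed boundary component. A saddle $p$ has $k_p\geq1$ stable and $k_p$ unstable branches, which alternate around it. Interior saddles have $k_p=2$. A \textbf{sector} is one of the $2k_p$ corners between consecutive branches. If an iterate $g$ of $f$ preserves each branch of $p$, then:
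\begin{enumerate}[(S1)]
\item The fixed point index of $g$ at $p$ is $1-k_p$.
\item A point other than $p$ whose forward $g$-orbit stays sufficiently near $p$ lies on a stable branch.
\item Take a sector with stable side $S$ and unstable side $L$, a compact arc $I\subset S$, and a point $z\in L$. Consider a path which starts on $I$ and crosses a fixed thin collar of $I$ on the side facing the sector. For large $n$, the map $g^n$ sends an initial piece of this path through the sector to a path following $L$ from $p$ to $z$, on the side facing the sector. Its distance to $L$ tends to zero as $n \to \infty$, uniformly in the path.
\end{enumerate}
For an interior saddle these follow from the Hartman--Grobman theorem. A sector of a boundary saddle contains an arc of $\partial Z$ between two consecutive periodic points, and one applies that theorem at both ends of the arc.

Choose a periodic point of $\phi$ over $p$ and a quadrant at this point contained in $Z$. The quadrant has continuous coordinates $(x,y)\in[0,2]^2$ in which $g(x,y) = (2x,y/2)$. We call
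$$Q := \{0\leq x,y\leq 1,\ xy\leq 1/8\}$$
a \textbf{box} at $p$. Boxes can be taken arbitrarily small.

\subsection{Mapping tori and asymptotic cycles}\label{subsec:cycles} The mapping torus of $f$ is $M_f := [0,1]_t\times\Sigma/(1,x)\sim(0,f(x))$. Fix $\lambda\in H^1(M_f;\bR)$, and a closed one-form $\alpha$ on $\Sigma$ representing its restriction to the fiber. Given $x \in \Sigma$, choose a path $\gamma$ in $\Sigma$ from $x$ to $f(x)$. Let $\theta(x)$ be $\int_\gamma\alpha$ plus the value of $\lambda$ on the loop which follows $[0,1]\times\{x\}$ and returns along $\gamma$. This is independent of $\gamma$, and for any path $\sigma$ from $x$ to $y$,
\begin{equation}\label{eq:theta}
\theta(y)-\theta(x) = \int_{f(\sigma)}\alpha-\int_\sigma\alpha.
\end{equation}
The \textbf{asymptotic cycle} $\rho(\nu)\in H_1(M_f;\bR)$ of a finite invariant measure $\nu$ is defined by $\langle\lambda,\rho(\nu)\rangle = \int\theta\,d\nu$. For the counting measure on a periodic orbit $\cO$, it is the integral class $[\cO]$ of the corresponding loop. For a diffeomorphism $\psi$ of a closed surface preserving an area form $\Omega$, the class $\rho(\Omega)$ is Poincar\'e dual to the closed two-form $\Omega_\psi$ induced on $M_\psi$.

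\subsection{Capping off} The following is a variant of \cite[Proposition 4.1]{PP25}.

\begin{lem}\label{lem:extension}
Fix $\phi\in\Diff(Z,\omega)$. Form a closed surface $(\widehat Z,\Omega)$ by attaching disks to $\partial Z$, using disks of equal area for boundary components in the same $\phi$-orbit. Then $\phi$ extends to an element of $\Diff(\widehat Z,\Omega)$.
\end{lem}

\begin{proof}
Extend $\phi$ to a diffeomorphism $\psi$ of $\widehat Z$. The form $\psi^*\Omega-\Omega$ vanishes on $Z$ and has integral zero on each attached disk $D$. Choose a primitive on a slightly larger disk $D'$. It is exact on the annulus $D' \cap Z$, so after subtracting an exact form it is supported in $D$. Moser's argument with these primitives makes $\psi$ area-preserving without changing it on $Z$.
\end{proof}

\section{Branches of area-preserving maps}\label{sec:branches}

In this section $\phi$ is a regular map. A saddle is \textbf{tangled} if one of its branches meets a branch of the opposite type, belonging to any saddle. Otherwise it is \textbf{free}. We will prove the following.

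\begin{prop}\label{prop:free}
Suppose that $f$ has a free saddle. Then the set $\cS$ of periodic points of $f$ is finite and consists of free saddles, every branch is dense in $\Sigma$, and
\begin{equation}\label{eq:count}
\sum_{p\in\cS}(k_p-1) = 2\genus(\Sigma)-2.
\end{equation}
\end{prop}

In this case we call $\phi$ \textbf{free}. We call $\phi$ \textbf{tangled} if it has saddles and all of them are tangled. Since elliptic points are accompanied by saddles, a regular map is free, is tangled, or has no periodic points.

\subsection{Closures of branches} We use the following known result. Part (a) is from \cite{Mat81, Oli87}, and part (b) is from \cite[Theorem 1.2]{OC22}, which extends \cite{Mat81}.

\begin{thm}\label{thm:mather}
Let $g$ be an area-preserving diffeomorphism of a closed surface, and let $L$ be an invariant branch of a hyperbolic fixed point.
\begin{enumerate}[(a)]
\item A compact connected invariant set which meets $L$ contains $L$.
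\item Suppose that the fixed points in $\overline L$ are nondegenerate and that $L$ is not a saddle connection. Then $L$ accumulates on both adjacent branches through the adjacent quadrants.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:closures}
All branches of a saddle $p$ have the same closure $K_p\subset\Sigma$, which contains no elliptic point. If $K_p$ contains a saddle $q$ or meets a branch of $q$, then $K_q\subset K_p$, and every branch of $p$ meets the interior of every box at $q$.
\end{lem}

\begin{proof}
Apply Theorem~\ref{thm:mather} to iterates of an extension from Lemma~\ref{lem:extension}. By transversality, no branch in $Z \setminus \partial Z$ is a connection. Suppose the closure of a branch $L$ in $Z$ contains a hyperbolic periodic point $x$. Iterating points of $L$ near $x$ shows that $\overline L$ meets a branch of $x$ in $Z \setminus \partial Z$, and so contains it.

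By Theorem~\ref{thm:mather}, the closure of a branch of an interior saddle contains the adjacent branches. The closure of a branch of a boundary saddle contains the adjacent arcs of $\partial Z$, hence their endpoints, hence again the adjacent branches. So $K_p$ is well-defined.

If $K_p$ meets a branch of $q$, then it contains $q$ by invariance. If it contains $q$, then by the first paragraph it contains a branch of $q$, so $K_q\subset K_p$. By Theorem~\ref{thm:mather}(b), $K_q$ meets the interior of each box at $q$. Finally, a branch of $p$ cannot enter a periodic closed disk which does not contain $p$. This excludes elliptic points.
\end{proof}

\begin{lem}\label{lem:tangled}
Let $p$ be a tangled saddle. Then any saddle $r$ with $p\in K_r$ is tangled. Moreover, every unstable branch with closure $K_p$ meets every stable branch with closure $K_p$.
\end{lem}

\begin{proof}
Choose intersecting unstable and stable branches $L$ and $S$, one of which belongs to $p$. Both have closure $K_p$ by Lemma~\ref{lem:closures}. We claim that any branch $B$ with $\overline B\supset K_p$ meets $L\cup S$.

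The set $L\cap S$ is infinite. So long closed initial segments of $L$ and $S$ form a finite graph $Y$ with $b_1(Y)>2\genus(\Sigma)$, and $\Sigma\setminus Y$ is disconnected. If $B$ misses $Y$, some component $D$ of $\Sigma\setminus Y$ misses $\overline B$. As $Y\subset\overline B$, the set $D$ is a component of $\Sigma\setminus\overline B$. It is periodic because $\mu$ is finite, so its frontier is invariant under an iterate preserving $L$ and $S$. This frontier lies in $Y$ and contains a point on exactly one of $L$ and $S$. The orbit of such a point leaves $Y$, a contradiction.

The claim gives the first assertion. It also shows that any stable branch $S'$ with closure $K_p$ meets $L$. Applying it to the pair $(L,S')$ gives the second assertion.
\end{proof}

\subsection{An index inequality} Write $\ind(g,K)$ for the sum of the indices of the fixed points of $g$ in $K$. Recall that an isolated fixed point of an orientation- and area-preserving surface homeomorphism has index at most $1$ \cite{PS87}. Arguments related to the next lemma appear in \cite{Xia06, Kor10, LCS22}.

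\begin{lem}\label{lem:index}
Let $K \subset \Sigma$ be non-empty, compact, connected, and invariant under an iterate $g$ of $f$. If $K\neq\Sigma$, there are $n\geq1$ and a connected open neighborhood $N$ of $K$ such that
$$\ind(g^n,K)\leq1-2\genus(N).$$
If $K=\Sigma$, there is $n \geq 1$ such that $\ind(g^n,K)\leq 2-2\genus(\Sigma)$.
\end{lem}

\begin{proof}
Any $A\in GL(d,\bZ)$ satisfies $\tr A^n\geq d$ for some $n\geq1$. Indeed, choose $n$ so that the eigenvalues of $A^n$ have arguments near zero. Their moduli have product $1$, hence sum at least $d$, and the trace is an integer. The Lefschetz formula now settles the case $K=\Sigma$.

Suppose $K\neq\Sigma$. By duality $H_1(\Sigma\setminus K)$ injects into $H_1(\Sigma)$. So the components of $\Sigma\setminus K$ have finite type, and all but finitely many are disks. Each is periodic. If $g^n$ preserves a component $U$, apply the Lefschetz formula to the end compactification of $U$. Every fixed end has index at most $1$. Therefore $\ind(g^n,U)$ is at least the Lefschetz number of $g^n$ on $H_c^*(U)$, which is $1$ for a disk.

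Let $O$ be a non-empty invariant union of finitely many components, including all those which are not disks. Set $K_0 := \Sigma\setminus O$, a connected proper subset. The exact sequence relating $H_c^*(O)$, $H^*(\Sigma)$ and $\check H^*(K_0)$ gives
$$\ind(g^n,K)\leq\ind(g^n,K_0)\leq 1-\tr\big(g^n|_{\check H^1(K_0)}\big).$$
For suitable $n$ the trace is at least the rank of $\check H^1(K_0)$, hence at least the rank of $H^1(\Sigma)\to\check H^1(K)$. For small $N$ this equals the rank of $H^1(\Sigma)\to H^1(N)$, which is at least $2\genus(N)$.
\end{proof}

\subsection{Free saddles} The next lemma uses the first entry argument of \cite{Oli87, LCS22}.

\begin{lem}\label{lem:graph}
Let $\cS$ be a finite set of free saddles, and suppose $q\in\cS$ lies in $K_p$ for all $p\in\cS$. Let $Q$ be a box at $q$ for an iterate $g$ preserving all branches of $\cS$. Then $Q\cup\bigcup_{p \in \cS} K_p$ contains a connected graph $G$ with vertex set $\cS$ such that:
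\begin{itemize}
\item Each edge follows a branch to $Q$ and then runs inside $Q$ to $q$.
\item The genus $h$ of a regular neighborhood of $G$ satisfies $\sum_{p\in\cS}(k_p-1)\leq 2h-1$.
\end{itemize}
\end{lem}

\begin{proof}
Set $m := \sum_{p \in \cS} k_p$. Follow each branch from its saddle to its first point $z$ in $Q$, ignoring an initial segment along an axis of $Q$. This point exists by Lemma~\ref{lem:closures}. It is off the axes, since the branches are pairwise disjoint. For an unstable branch $g^{-1}(z)\notin Q$, so $y(z)>1/2$ and $x(z) < 1/4$. For a stable branch the reverse holds. Joining each $z$ radially to the origin produces an embedded graph $G$ with $2m$ edges.

Orient unstable edges away from their saddles and stable edges toward their saddles. Incoming and outgoing edges alternate at each vertex, except in the sector containing $Q$. There we see, in order, the stable side of the sector, the $m$ incoming unstable edges, the $m$ outgoing stable edges, and the unstable side. So exactly $m$ corners of $G$ lie between two incoming edges.

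A boundary circle of the regular neighborhood which avoids these corners is a directed cycle. It must then pass from the head of an unstable edge to the tail of a stable edge, and only one corner allows this. So there are at most $m+1$ boundary circles. Hence $2-2h\leq|\cS|-2m+(m+1)$, which is the stated inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
The proof has $2$ steps.

\noindent\textbf{Step 1:} We prove the proposition up to a parity ambiguity. If $p$ is free, then all periodic points in $K_p$ are free saddles, by Lemmas~\ref{lem:closures} and \ref{lem:tangled}. Only finitely many saddles have $k_p=1$, so Lemma~\ref{lem:graph} bounds the length of a chain $K_p\supsetneq K_{p_1}\supsetneq K_{p_2}\supsetneq\cdots$. Hence $K_p$ contains a set $K=K_q$ which is \emph{minimal}, meaning that $K_r=K$ for every saddle $r\in K$. By the same lemma, the set $\cS$ of periodic points in $K$ is finite. Put $\kappa := \sum_{r\in\cS}(k_r-1)$.

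If $K\neq\Sigma$, then (S1) and Lemma~\ref{lem:index} give $\kappa\geq2\genus(N)-1$. Lemma~\ref{lem:graph}, with $Q\subset N$, gives the reverse inequality. If $K=\Sigma$, we get $2\genus(\Sigma)-2\leq\kappa\leq2\genus(\Sigma)-1$. In summary:
\begin{equation}\label{eq:parity}
\text{if $\kappa$ is even, then $K=\Sigma$ and $\kappa=2\genus(\Sigma)-2$.}
\end{equation}

\noindent\textbf{Step 2:} We remove the ambiguity with a double cover. Let $\Sigma'\to\Sigma$ be a connected double cover, with involution $\iota$. An iterate of $\phi$ lifts to a regular map of the corresponding cover of $Z$. The preimage $\cS'$ of $\cS$ consists of free saddles, and $K_{r}$ projects onto $K$ for each $r\in\cS'$. If $K'$ is a minimal one among these sets, then $\cS'\subset K'\cup\iota(K')$. So all of them are minimal.

There are finitely many double covers. We can therefore choose $Q$ so small that, in each of them, the lift of $Q$ at a point $q'$ meets $K_{r}$, for $r \in \cS'$, only if $q'\in K_{r}$. Let $G$ be given by Lemma~\ref{lem:graph}. By minimality, the two endpoints $r$ and $q'$ of any lifted edge satisfy $K_r = K_{q'}$.

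Since $h\geq1$, the preimage of $G$ is connected in some double cover. There all points of $\cS'$ lie in one minimal set $K'$, and the corresponding sum is $2\kappa$. By \eqref{eq:parity}, $K'=\Sigma'$ and $2\kappa=-\chi(\Sigma')=-2\chi(\Sigma)$. The proposition follows.
\end{proof}

\section{Area-preserving maps without homoclinic points}\label{sec:free}

In this section $\phi$ is a free regular map and $\cS$ is the set of periodic points of $f$. By \eqref{eq:count}, $\Sigma$ has positive genus. Write $\Sigma^* := \Sigma\setminus\cS$, and let $\Pi$ be its universal cover, which is a plane.

\subsection{The mapping class} Le Calvez \cite{LC22} proved the following. If an orientation-preserving, non-wandering homeomorphism of a closed surface of genus at least two has finitely many periodic points, then some iterate is isotopic to the identity relative to these points.

\begin{lem}\label{lem:isotopy}
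Some iterate $g=f^n$ preserves every branch and is isotopic to the identity on $\Sigma^*$. Its lift $\wt g:\Pi\to\Pi$ commuting with the deck group preserves every lift of every branch.
\end{lem}

\begin{proof}
In genus at least two, the first assertion is Le Calvez's theorem. In genus one, apply the theorem to a finite cover of higher genus branched over $\cS$. An automorphism of the free group $\pi_1(\Sigma^*)$ which is inner on a finite index subgroup is inner, since roots are unique. So an iterate of $f$ is homotopic, hence isotopic, to the identity on $\Sigma^*$.

Compactify $\Sigma^*$ by $\partial Z$ and by the circles of directions at the interior saddles. The fixed points of $g$ on the circle over $p$ are Nielsen equivalent and have total index $-k_p$, and there are no interior fixed points. So every non-empty Nielsen class has negative index. For a map homotopic to the identity, only the class of $\wt g$ can have non-zero index. Thus $\wt g$ fixes every lift of every fixed point, and so preserves the lifted branches issuing from them.
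\end{proof}

\begin{prop}\label{prop:one_orbit}
If $\cS$ is a single orbit, then $\phi$ has no interior periodic points and satisfies condition \textup{(ii)} of Definition~\ref{defn:exceptional}.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:isotopy} and Nielsen's realization theorem, $f$ is isotopic relative to $\cS$ to a homeomorphism $r$ of finite order. If $r^j\neq\operatorname{id}$, all of its fixed points have index $1$, so
$$|\Fix(r^j)| = \ind(f^j,\Sigma)\leq|\Fix(f^j)| = |\Fix(r^j)\cap\cS|.$$
Hence $r$ generates a free action on $\Sigma^*$. The quotient has one puncture. The loop around it is a product of commutators, so it lifts to a loop in the cyclic cover $\Sigma^*$. Therefore the action is free on all of $\Sigma$, and $r$ has order $|\cS|$.

If $Z$ were closed, \eqref{eq:count} would give $|\cS|=-\chi(\Sigma)$, and $\Sigma/r$ would be a closed orientable surface of Euler characteristic $-1$. So $\partial Z\neq\emptyset$, and $\cS$ is the set of boundary components.
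\end{proof}

The rest of the section proves the following.

\begin{prop}\label{prop:two_orbits}
If $\cS$ contains at least two orbits, then $\phi$ is a $C^\infty$-limit of tangled regular maps in its Hamiltonian isotopy class.
\end{prop}

Choose $p,q\in\cS$ in different orbits. Let $H \in C^\infty(Z)$ equal $1$ near the orbit of $q$ and $0$ near the rest of $\cS$. Set $\phi_\tau := \phi\circ\psi_H^\tau$. We will derive a contradiction from the following assumption:
\begin{enumerate}
\item[$(*)$] There is $\delta>0$ such that, for $|\tau|\leq\delta$, the map $\phi_\tau$ has no periodic point in $\Sigma^*$, and its stable and unstable branches are disjoint.
\end{enumerate}
Under $(*)$ each $\phi_\tau$ is regular and free, so its branches are dense by Proposition~\ref{prop:free}. Write $g_\tau := \phi_\tau^n$ and let $\wt g_\tau$ be the continuation of $\wt g$. Near $\cS$, neither $g_\tau$ nor the initial segments of the branches depend on $\tau$. So every lifted branch $\wt L$ has a continuation $\wt L_\tau$, which is $\wt g_\tau$-invariant.

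\subsection{Brouwer lines} A properly embedded line $\ell\subset\Pi$, with complementary half-planes $\ell^\pm$, is a \textbf{Brouwer line} of $\wt g$ if $\wt g(\ell) \subset \ell^+$ and $\wt g^{-1}(\ell) \subset \ell^-$. Then $\wt g(\ell\cup\ell^+)\subset\ell^+$. An orbit \textbf{crosses} $\ell$ if it meets both $\ell^-$ and $\ell^+$.

The map $\wt g$ has no fixed points. By \cite{LC05}, $\Sigma^*$ carries an oriented topological foliation such that, in $\Pi$, each point $x$ is joined to $\wt g(x)$ by a path positively transverse to the lifted foliation. In particular, lifted leaves are Brouwer lines. By \cite[Proposition 3.4]{LC08}, if $x$ projects close to $\cS$, the path can be chosen to project close to $\cS$. The next lemma appears in \cite{LCS22}, following \cite{LR13}; we recall the argument.

\begin{lem}\label{lem:foliation}
The foliation can be chosen so that either it has a compact leaf, or all leaves are closed subsets of $\Sigma^*$.
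\end{lem}

\begin{proof}
Take a flow box with horizontal plaques around a point $y \in \Sigma^*$. Points near $\cS$ have transverse paths avoiding it. Any other point has a transverse path which is vertical near each passage through $y$, and modifying its ends gives such paths for nearby points. By compactness there is a smaller flow box $B$ around $y$ such that every point has a transverse path meeting $B$ only in vertical segments. These paths stay transverse if we replace the plaques of $B$ by any foliation by graphs. If a leaf passes twice through the interior of $B$, such a replacement closes it up. If this happens for no $y$, then all leaves are closed subsets.
\end{proof}

\begin{lem}\label{lem:crossing}
Assume $(*)$. After decreasing $\delta$, there is a finite union $C$ of disjoint properly embedded curves in $\Sigma^*$ such that, for $|\tau|\leq\delta$:
\begin{enumerate}[(a)]
\item Every lift of a component of $C$ is a Brouwer line of $\wt g_\tau$.
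\item The forward $\wt g_\tau$-orbit of any point on a lifted unstable branch crosses infinitely many of these lines.
\end{enumerate}
\end{lem}

\begin{proof}
We take for $C$ a finite union of leaves which are closed subsets. Then (a) holds for small $\tau$, because $g_\tau^{\pm1}=g^{\pm1}$ outside a compact set. By (S2) and $(*)$, there is a compact set $E\subset\Sigma^*$, independent of $\tau$, which the forward orbit of any point on an unstable branch visits infinitely often.

Suppose first that all leaves are closed subsets. Any $x \in \Pi$ is separated from $\wt g(x)$ by a lifted leaf, and the same leaf works for nearby points and small $\tau$. Finitely many leaves of $\Sigma^*$ therefore suffice for all points over $E$. Their union satisfies (b).

Otherwise, let $C$ be a compact leaf. Fix $\tau$, and call the lifts of $C$ simply \emph{lines}. By invariance, if a lifted unstable branch meets $\ell\cup\ell^-$, then its initial end lies in $\ell^-$. If a lifted stable branch meets $\ell$, then its initial end lies in $\ell^+$. We prove (b) in $3$ steps.

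\noindent\textbf{Step 1:} We cut $\Sigma$ into rectangles. The orbits crossing a given line fill an open set, so by density every branch meets $C$. Let $G$ be the union of $C$, $\cS$, and the initial segments of the branches up to their first points on $C$. Unstable segments arrive on the negative side of $C$, and stable segments on the positive side. With $m := \sum_{r \in \cS} k_r$, we have $\chi(G)=|\cS|-2m$, and $\chi(\Sigma)=|\cS|-m$ by \eqref{eq:count}. So the Euler characteristics of the faces of $G$ sum to $m$.

The faces have $4m$ corners on $C$ in total. The boundary of a face alternates between arcs of $C$ and \emph{sides}, each made of a stable and an unstable segment. A side joins the positive and negative sides of $C$. So the number of corners of each face is a positive multiple of $4$, and there are at most $m$ faces. It follows that each face is a disk with four corners. It has two sides, one \emph{end} on the positive side of $C$, and one end on the negative side. We call the lifts of the faces to $\Pi$ \emph{rectangles}.

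\noindent\textbf{Step 2:} We show that a lifted unstable branch $\wt L$ meets each line $\ell$ in a bounded set. By Poincar\'e recurrence, some orbit crosses another line $\ell_0$ and at a later time crosses $\ell$. Then $\ell_0\cup\ell_0^-\subset\ell^-$. By density we can take this orbit on a lifted stable branch. Follow that branch from its initial end to its first point on $\ell_0$, and continue along $\ell_0$ to infinity. This is a properly embedded curve $W$. It meets $\ell$ in a compact set and has its ends on opposite sides of $\ell$, so it separates the two ends of $\ell$.

Let $T$ generate the stabilizer of $\ell$ in the deck group. The half-planes $T^j(\ell_0\cup\ell_0^-)$ are pairwise disjoint, and $\wt L$ can only meet one which contains its initial end. So $\wt L$ misses $T^jW$ for all but at most one $j$. Taking $j$ very positive and very negative separates a given point of $\wt L\cap\ell$ from both ends of $\ell$. This proves the claim.

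\noindent\textbf{Step 3:} Suppose a forward orbit on $\wt L$ crosses only finitely many lines. It eventually stays in one component $V$ of the complement of the lines. Call a boundary line $\ell$ of $V$ an \emph{entrance} if $V\subset\ell^+$, and an \emph{exit} otherwise. Each rectangle in $V$ joins an entrance to an exit, and $\wt L$ can enter it only through an end.

The negative half-planes of the entrances are disjoint, so $\wt L$ meets at most one entrance. By Step 2, it meets finitely many ends of rectangles there. When $\wt L$ first reaches a given exit, it does so along its initial segment or through one of these rectangles. So it meets finitely many exits, and by Step 2 finitely many rectangles of $V$.

The part of a closed rectangle lying over $E$ is compact. Our orbit therefore has an accumulation point in $\Pi$. This is impossible, since every point of $\Pi$ is wandering for $\wt g_\tau$ by Brouwer's translation theorem.
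\end{proof}

From now on a \emph{line} is a lift of a component of $C$. The lines form a locally finite family.

\begin{lem}\label{lem:persistence}
Assume $(*)$. If a lifted unstable branch $\wt L_0$ meets a line $\ell$, then $\wt L_\tau\cap\ell$ is non-empty and closed for all $|\tau|\leq\delta$.
\end{lem}

\begin{proof}
Let $I$ be an initial segment common to all $\wt L_\tau$. Consider the set $\mathcal U$ of pairs $(x,\tau)\in I\times[-\delta,\delta]$ for which the forward $\wt g_\tau$-orbit of $x$ enters $\ell^+$. It is open and non-empty.

Suppose $(x,\tau)\notin\mathcal U$. Then the orbit of $x$ stays in $\ell^-$. It crosses infinitely many lines, and only finitely many lines separate $x$ from $\ell$. So it crosses a line $\ell_1$ with $\ell\subset\ell_1^-$, and then $\ell_1^+\subset\ell^-$. The orbits of nearby pairs also enter $\ell_1^+$ and remain there. Thus $\mathcal U$ is closed, and $\mathcal U=I\times[-\delta,\delta]$.

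The segment $I$ meets $\ell^-$, so $\wt L_\tau$ meets $\ell$. By compactness, some iterate of a fundamental domain of $\wt L_\tau$ lies in $\ell^+$, as does the rest of the branch after it. The part before it is properly embedded, so $\wt L_\tau \cap \ell$ is closed.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:two_orbits}} The proof has $4$ steps. The first three assume $(*)$.

\noindent\textbf{Step 1:} We assign an action to each lifted unstable branch. Let $\beta$ be a primitive of the area form on $\Pi$, and choose functions $A_\tau$ with $dA_\tau=\wt g_\tau^*\beta-\beta$. For $z\in\wt L_\tau$, set
$$a_\tau(\wt L) := A_\tau(z)-\int_z^{\wt g_\tau(z)}\beta,$$
integrating along $\wt L_\tau$. Differentiating in $z$ shows that this is independent of $z$.

We have $\partial_\tau g_\tau=Dg_\tau(X_{H_\tau})$, where $H_\tau := \sum_{j=0}^{n-1}H\circ\phi_\tau^j$. By Cartan's formula we may normalize $A_\tau$ so that $\partial_\tau A_\tau=H_\tau+(\wt g_\tau^*\beta)(X_{H_\tau})$. Take $z$ near the initial end, where $H_\tau$ is constant. For lifts $\wt L$ and $\wt L'$ of unstable branches of $p$ and $q$ respectively, we obtain
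\begin{equation}\label{eq:variation}
a_\tau(\wt L')-a_\tau(\wt L) = a_0(\wt L')-a_0(\wt L)+n\tau.
\end{equation}

\noindent\textbf{Step 2:} Fix a line $\ell$. We show that any two distinct lifted unstable branches $\wt L$, $\wt L'$ which meet $\ell$ at $\tau=0$ have different actions for all $|\tau|\leq\delta$.

By Lemma~\ref{lem:persistence}, there is an arc $\sigma\subset\ell$ from $z\in\wt L_\tau$ to $z'\in\wt L'_\tau$ whose interior misses both branches. Let $J$ and $J'$ be the arcs of the branches from $z$ and $z'$ to their images. Then $J\cup\wt g_\tau(\sigma)\cup J'\cup\sigma$ is a Jordan curve, bounding a disk $R$. The part of $\wt L_\tau$ before $z$ is unbounded and misses $\partial R$, so it lies outside $R$. Therefore $R$ lies along $J$ on the side of $\wt L_\tau$ from which $\sigma$ leaves. By Stokes' theorem,
\begin{equation}\label{eq:area}
a_\tau(\wt L')-a_\tau(\wt L) = \int_J\beta+\int_{\wt g_\tau(\sigma)}\beta-\int_{J'}\beta-\int_\sigma\beta = \pm\operatorname{area}(R)\neq0.
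\end{equation}
The sign is positive exactly when $\sigma$ leaves $\wt L_\tau$ on its left. The arc $\wt g_\tau(\sigma)$ leaves on the same side as $\sigma$, so the part of $\wt L_\tau$ after $J$ is outside $R$ too. By symmetry, neither branch meets the interior of $R$.

\noindent\textbf{Step 3:} We find small action differences. Take $\tau=0$ in Step 2, and let $B$ be any unstable branch. By density, some lift $\wt B$ meets the interior of $R$. It is unbounded and distinct from $\wt L$ and $\wt L'$, so it meets $\sigma\cup\wt g(\sigma)$. By invariance it meets $\sigma$. Apply the sign rule to the subarc of $\sigma$ from $z$ to the first point of $\wt B$, and to the subarc from $z'$ back to the last point of $\wt B$. It shows that $a_0(\wt B)$ lies strictly between $a_0(\wt L)$ and $a_0(\wt L')$.

Now let $\wt L$ and $\wt L'$ lift branches of $p$ and $q$ and meet $\ell$; such lifts exist by density. Insert between them a lift $\wt B'$ of a branch of $q$. Then insert between $\wt B'$ and $\wt L'$ a lift $\wt B$ of a branch of $p$. One of the pairs $(\wt L,\wt B')$ and $(\wt B,\wt L')$ has at most half the action difference of $(\wt L,\wt L')$. Repeating this, we reach a pair with $|a_0(\wt L')-a_0(\wt L)|<n\delta$. By \eqref{eq:variation} its action difference vanishes for some $|\tau|<\delta$, contradicting \eqref{eq:area}.

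\noindent\textbf{Step 4:} We have shown that $(*)$ fails. So for arbitrarily small $\tau$, the map $\phi_\tau$ has an additional interior periodic point, or an intersection of a stable and an unstable branch. A further small local perturbation makes the point nondegenerate or the intersection transverse. It then persists, together with the saddles in $\cS$ and the numbers $k_r$, on an open subset of the Hamiltonian isotopy class. By Proposition~\ref{prop:free}, and in particular \eqref{eq:count}, no regular map in this open set is free. They are therefore tangled. \qed

\section{Area-preserving maps with homoclinic points}\label{sec:tangled}

\subsection{Homology classes of periodic orbits} The following proposition replaces the rationality hypothesis.

\begin{prop}\label{prop:span}
If $\phi$ is a tangled regular map, then $\rho(\mu)$ lies in the span of the classes $[\cO]\in H_1(M_f;\bR)$ of the periodic orbits of $f$.
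\end{prop}

\begin{proof}
Let $\lambda\in H^1(M_f;\bR)$ vanish on all periodic orbits, and take $\alpha$ and $\theta$ as in \S\ref{subsec:cycles}. Then $\theta$ sums to zero over every periodic orbit. We show in $3$ steps that the sums $\theta_n := \sum_{j=0}^{n-1}\theta\circ f^j$ are uniformly bounded. This gives $\langle\lambda,\rho(\mu)\rangle=0$, as required.

\noindent\textbf{Step 1:} We show that $\alpha$ has zero integral over every loop in a finite union of closed initial segments of branches. Suppose $z$ lies on an unstable branch of $p$ and a stable branch of $p'$. Let $w(z)$ be the integral of $\alpha$ along these branches from $p$ through $z$ to $p'$. Form a directed graph whose vertices are the sectors. It has an edge of weight $w(z)$ from $s$ to $s'$ for each intersection $z$ of the unstable side of $s$ with the stable side of $s'$.

We claim that each directed cycle $z_1,\ldots,z_k$ has weight zero. Choose an iterate $g$ preserving the branches involved. Near $z_i$, take coordinates in which the unstable branch is horizontal and the stable branch is vertical. Let $R_i$ be a small square with a corner at $z_i$, lying on the sides of the two branches which face the two sectors. Fix a large $n$. By (S3), any path crossing $R_i$ horizontally has a subpath which $g^n$ carries through the next sector to a path crossing $R_{i+1}$ horizontally. By the fixed point theorem for maps with this stretching property \cite{PZ04}, there is a periodic orbit following the cycle in this manner. Since $\theta$ sums to zero over the orbits of the saddles, \eqref{eq:theta} shows that its sum along this orbit is $\sum_i w(z_i)$. This proves the claim.

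Intersecting branches have the same closure. By Lemma~\ref{lem:tangled}, there is an edge from any sector to any other in the same component of the directed graph. So the weights have the form $b(s')-b(s)$ for a function $b$ of the sectors. Two sectors sharing a branch have edges of equal weight to, or from, a common sector. Hence $b$ depends only on the saddle. The function equal to $b(p)+\int_p^x\alpha$ at a point $x$ on a branch of $p$ is then well-defined, and it is a primitive of $\alpha$ along the branches.

\noindent\textbf{Step 2:} We cover $\Sigma$ by two sets on which $\alpha$ is exact. Call an open disk a \emph{polygon} if it contains a periodic point and is bounded by a Jordan curve made of finitely many arcs of branches. Every elliptic point lies in a polygon. So does every saddle $p$. Indeed, the two sides of a sector intersect transversely, so by (S3) they are joined within the sector, close to $p$, by an unstable arc followed by a stable arc. These paths and the local branches contain a Jordan curve around $p$.

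Let $O$ be the union of all polygons, an invariant open set. A loop in $O$ is covered by finitely many polygons, and can be pushed out of them one at a time onto their boundaries. By Step 1, $\alpha$ has a primitive $F_O$ on $O$.

The compact invariant set $X := \Sigma\setminus O$ has no periodic points. At most $\genus(\Sigma)$ of its components fail to have a planar neighborhood. Any such component is periodic, so it contains a periodic point by Lemma~\ref{lem:index}. Hence there are none. It follows that $X$ lies in the interior of a compact subsurface $N\neq\Sigma$ with planar components. Since $\partial N\subset O$, the form $\alpha$ has a primitive $F_N$ on $N$.

\noindent\textbf{Step 3:} We bound $\theta_n$. Finitely many components of $O$ meet the compact set $\Sigma\setminus\operatorname{int}N$. Let $O'$ be the union of these and their iterates, which is again a finite union. Each component of $O'\cap N$ contains a circle of $\partial N$ or is a component of $O'$. So $F_O-F_N$ takes finitely many values on $O'\cap N$, and $F_O$ is bounded on $O'$.

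By \eqref{eq:theta}, the function $\theta-(F_O\circ f-F_O)$ is constant on each component of $O'$. Each component contains a periodic point, so these constants sum to zero over each cycle of components. Thus the $\theta_n$ are uniformly bounded on $\overline{O'}$. Any component of the invariant set $\Sigma\setminus O'\subset\operatorname{int}N$ meets $\overline{O'}$, and $\theta_n-(F_N\circ f^n-F_N)$ is constant on it. So the $\theta_n$ are uniformly bounded on $\Sigma$.
\end{proof}

\subsection{A consequence of the Weyl law} Let $\psi$ be a rational map of a closed surface $(\widehat Z,\Omega)$ of area $B$. We regard Hamiltonians $H$ vanishing near $t=0$ and $t=1$ as functions on $M_\psi$. The spectral invariants of periodic Floer homology provide integers $d_m\to\infty$, one-cycles $\Theta_m$ in $M_\psi$, and real numbers $c_m(H)$ with the following properties. These are proved in \cite{CGPZ21} and collected in \cite[\S2]{Pra24}; our normalization absorbs the term $\int_{\Theta_m}H\,dt$ appearing there.
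\begin{itemize}
\item (Continuity) $|c_m(H)-c_m(K)|\leq d_m\|H-K\|_{C^0}$.
\item (Spectrality) $c_m(H)=\int_W\Omega_\psi+\int_\Theta H\,dt$ for some finite sum $\Theta$ of closed orbits of $\partial_t+X_H$ and some integral two-chain $W$ with $\partial W=\Theta-\Theta_m$.
\item (Weyl law) $(c_m(H)-c_m(0))/d_m\to B^{-1}\int_{M_\psi}H\,dt\wedge\Omega_\psi$ as $m \to \infty$.
\end{itemize}
We differentiate them using a version of Sard's theorem, which avoids parametric transversality.

\begin{lem}\label{lem:sard}
Let $\tau$, $A$, $G$ be smooth functions on a second countable manifold $Y$, and let $c:\bR\to\bR$ be Lipschitz. For almost every $s \in \bR$, any $z\in Y$ with
$$\tau(z)=s,\qquad A(z)=c(s),\qquad dA_z=G(z)\,d\tau_z$$
satisfies $G(z)=c'(s)$.
\end{lem}

\begin{proof}
Let $E$ be the set of $z$ which satisfy the three conditions for $s = \tau(z)$, and for which $c'(s)$ exists and differs from $G(z)$. We show that $\tau(E)$ is null by induction on $\dim Y$. Dimension zero is trivial. Set $\eta := dA-G\,d\tau$. The zeros of $\eta$ of finite order lie on countably many hypersurfaces, namely regular zero sets of derivatives of its coefficients. The inductive hypothesis handles these. Sard's theorem handles the critical points of $\tau$.

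Near any remaining $z\in E$, use coordinates $(\tau,x)$ with $z=(s,0)$. Then $\partial_xA$ vanishes to infinite order at $z$, and $\partial_\tau A(z)=G(z)$. For $z'=(s',x')\in E$ and any $k$, it follows that
$$c(s')-c(s) = A(z')-A(z) = G(z)(s'-s)+o(|s'-s|)+O(|z'-z|^k).$$
As $c'(s)\neq G(z)$, we get $|s'-s|=O(|z'-z|^k)$. Take $k>\dim Y$, and split the remaining points into countably many sets on which this estimate is uniform. Covering by small cubes shows that each set has null image.
\end{proof}

\begin{lem}\label{lem:closing}
Let $\psi$ be as above, and let $F\in C^\infty(\widehat Z)$ satisfy $\int F\,\Omega>0$. For any $\delta>0$, there are $\tau\in(0,\delta)$ and a periodic orbit $\cO$ of $\psi\circ\psi_F^\tau$ with $\cO(F)>0$.
\end{lem}

\begin{proof}
Fix a bump function $b(t)$ of integral one supported in $(0,1)$, and set $c(\tau) := c_m(\tau bF)$. By the Weyl law we can fix $m$ with $c(\delta)>c(0)$. Since $c$ is Lipschitz, $c'>0$ on a subset of $(0,\delta)$ of positive measure.

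Consider a triple $(\tau_0,\Theta,W)$ as in the spectrality property, where $\Theta$ consists of orbits through $x_1,\ldots,x_k$ of periods $n_1,\ldots,n_k$. For $(\tau,y_1,\ldots,y_k)$ near $(\tau_0,x_1,\ldots,x_k)$, follow $\partial_t+X_{\tau bF}$ from each $y_i$ for time $n_i$, and close up by a short geodesic in the fiber. Let $A$ be the action of these loops, computed by extending $W$ by thin strips. Let $G$ be the integral of $bF\,dt$ over them. Closed orbits are critical points of the action, so $dA=G\,d\tau$ wherever all the trajectories close up. There $G$ is the sum of $F$ over the corresponding periodic orbits, because $F$ is conserved by its own flow.

Countably many such charts account for all triples, up to homology of $W$. Apply Lemma~\ref{lem:sard} to their disjoint union. For almost every $\tau$, the derivative $c'(\tau)$ is a sum of terms $\cO(F)$ over periodic orbits of $\psi\circ\psi_F^\tau$. The lemma follows.
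\end{proof}

\subsection{Blowing up periodic orbits} For $u\in C^\infty(Z)$ with $\int_Zu\,\omega>0$, let $\cH_u \subset \Diff(Z,\omega)$ be the set of maps having an interior periodic orbit $\cO$ with $\cO(u)>0$ whose linearized return map does not have $1$ as an eigenvalue. This set is open.

\begin{prop}\label{prop:closing}
Let $\Phi$ be a Hamiltonian isotopy class and let $\phi\in\Phi$. Assume that either
\begin{enumerate}[(a)]
\item $\phi$ is regular and tangled, or
\item $\phi$ is rational, and the boundary components of $Z$ form at most one orbit.
\end{enumerate}
Then $\phi$ lies in the closure of $\cH_u\cap\Phi$ for every $u$ as above.
\end{prop}

\begin{proof}
The proof has $3$ steps.

\noindent\textbf{Step 1:} In case (a), we blow up finitely many orbits. By Proposition~\ref{prop:span}, $\rho(\mu)$ lies in the span $V$ of the classes of finitely many periodic orbits $\cO_1,\ldots,\cO_k$ of $f$. We include all orbits of boundary components among them. Let $P$ be the union of the interior ones.

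By the Birkhoff normal form and Borel's lemma, the return map at a point of $P$ can be written in Darboux coordinates as $N\circ E$. Here $N$ and $E$ are area-preserving, $N(-z)=-N(z)$, and $E$ is infinitely tangent to the identity. Cut off a generating function for $E^{-1}$ in a small disk. This gives a $C^\infty$-small Hamiltonian perturbation after which the return map is $N$ near the point. Do this once for each orbit in $P$, and transport the coordinates along the orbit. The classes $\rho(\mu)$ and $[\cO_i]$ do not change, and we continue to write $\phi$ for the perturbed map.

Replace each point of $P$ by a boundary circle, using the coordinates $(s,\vartheta)$ with $z=re^{i\vartheta}$ and $s=r^2/2$. The form $\omega=ds\wedge d\vartheta$ extends as an area form. Since $N$ is odd, $r^{-1}N(re^{i\vartheta})$ is smooth and even in $r$. It is therefore a smooth, non-vanishing function of $(s,\vartheta)$, and $\phi$ extends smoothly to the blown-up surface. In case (b), set $P := \emptyset$.

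\noindent\textbf{Step 2:} We cap off to obtain a rational map. In case (a), attach a disk of area $a_i > 0$ for each point of $\cO_i$. Let $\psi\in\Diff(\widehat Z,\Omega)$ be an extension from Lemma~\ref{lem:extension}. Collapsing the disks identifies $H_1(M_\psi)$ with $H_1(M_f)$, and takes the Poincar\'e dual of $[\Omega_\psi]$ to
$$\rho(\mu)+\sum_{i=1}^ka_i[\cO_i].$$
As the $a_i$ vary, these classes fill an open subset of $V$. Rational classes are dense in $V$, because it is spanned by integral classes. So we can choose the $a_i$ to make $\psi$ rational.

In case (b) there is nothing to do if $Z$ is closed. Otherwise, choose $v>0$ such that the periods of $\omega_\phi$ on $M_\phi$ lie in $v\bQ$, and cap off so that $\int\Omega\in v\bQ$. The complement of $M_\phi$ in $M_\psi$ is a single solid torus. So $H_2(M_\psi;\bQ)$ is spanned by the fiber and the image of $H_2(M_\phi;\bQ)$, and $\psi$ is rational.

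\noindent\textbf{Step 3:} We create the orbit. Extend $u$ by zero over the disks. Let $\chi:\widehat Z\to[0,1]$ be smooth and vanish near their boundary circles, and set
$$F := \chi u-(1-\chi)\max|u|.$$
If $\chi=1$ outside a set of small area, then $\int F\,\Omega>0$. Lemma~\ref{lem:closing} gives an arbitrarily small $\tau$ and a periodic orbit $\cO$ of $\psi\circ\psi_F^\tau$ with $\cO(F)>0$.

The function $F$ is constant near the circles. So the union of the closed disks is invariant, and $F$ defines a smooth Hamiltonian on $Z$. Since $F\leq0$ on the disks, $\cO$ is an interior periodic orbit of $\phi\circ\psi_F^\tau \in \Phi$. It satisfies $\cO(u)\geq\cO(F)>0$. A small local perturbation which keeps $\cO$ removes the eigenvalue $1$.
\end{proof}

\subsection{Proof of generic equidistribution}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Choose a sequence $(u_j)$ of smooth functions with positive integral which is $C^0$-dense among continuous functions with positive integral. The frontier of an open set is nowhere dense. So a generic $\phi\in\Phi$ is regular and lies on the frontier of none of the sets $\cH_{u_j}\cap\Phi$. Fix such a map. The proof has $3$ steps.

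\noindent\textbf{Step 1:} We sort out the cases. If $f$ has no periodic points, then $Z$ is closed. It is a torus by the Lefschetz formula and Lemma~\ref{lem:index}, and (B) holds. If $\phi$ is free and $f$ has one periodic orbit, then (B) holds by Proposition~\ref{prop:one_orbit}.

In all other cases $\phi$ is tangled or, by Proposition~\ref{prop:two_orbits}, a limit of tangled regular maps in $\Phi$. By Proposition~\ref{prop:closing}(a), it lies in the closure of each $\cH_{u_j}\cap\Phi$. Hence $\phi\in\bigcap_j\cH_{u_j}$. The remaining steps deduce (A) from this.

\noindent\textbf{Step 2:} We find weighted orbit sets. The normalized area measure lies in the weakly closed convex hull of the probability measures $\cO/|\cO|$ on interior periodic orbits. Otherwise, the Hahn--Banach theorem gives a continuous $u$ with
$$\int_Zu\,\omega>0>\sup_\cO\cO(u)/|\cO|,$$
and then $\phi \notin \cH_{u_j}$ for $u_j$ close to $u$. In particular $\phi$ has infinitely many periodic points, so it is tangled. By Lemma~\ref{lem:tangled}, every interior hyperbolic periodic point has a transverse homoclinic point.

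A small invariant disk around an elliptic point contains arcs of branches, and hence a hyperbolic periodic point. The measure on its orbit is close to that on the elliptic orbit. So the normalized area is a limit of convex combinations $\sum_ka_k\cO_k/|\cO_k|$ of distinct interior hyperbolic orbits, with $a_k > 0$.

\noindent\textbf{Step 3:} We remove the weights. Shadow the pseudo-orbit which goes $j$ times around $\cO_k$ and once along a fixed homoclinic excursion. For all large $j$, this gives a hyperbolic periodic orbit of minimal period $j|\cO_k|+O(1)$. Its probability measure tends to $\cO_k/|\cO_k|$ as $j \to \infty$. For large $n$ and each $k$, choose such an orbit of period $a_kn+O(1)$. These orbits are distinct, and the uniform measure on their union tends to $\sum_ka_k\cO_k/|\cO_k|$ as $n\to\infty$. A diagonal argument proves (A).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:equidistribution} and \ref{thm:homoclinic}]
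Take $\phi$ generic as above. Step 1 shows that $\phi\in\bigcap_j\cH_{u_j}$ unless condition (i) or (ii) of Definition~\ref{defn:exceptional} holds. If one of them holds, then $\Phi$ is rational because it is not exceptional, and Proposition~\ref{prop:closing}(b) gives the same conclusion. Steps 2 and 3 now yield (A) and the homoclinic points. A transverse homoclinic point forces positive entropy.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:full_group}]
The proof of Theorem~\ref{thm:dichotomy} applies with $\Diff(Z,\omega)$ in place of $\Phi$. Alternative (B) is excluded by the generic density theorems of \cite{CGPZ21} and \cite[Theorem 1.1]{PP25}.
\end{proof}

\end{document}
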